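\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\D{\mathbb D}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\pp{\mathcal P}
\def\ff{\mathcal F}
\def\aa{\mathcal A}
\def\ii{\mathcal I}
\def\jj{\mathcal J}
\def\bm{\mathbf m}
\def\ve{\varepsilon}
\def\len{\operatorname{len}}
\def\In{\operatorname{In}}
\def\Col{\operatorname{Col}}
\def\vol{\operatorname{vol}}

\title{The isoperimetric problem in the Brownian disk\\ and the Brownian plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the law of the Cheeger constant of the Brownian disk, that is, of the smallest ratio between the length of a loop and the volume that it encloses. If the disk has perimeter $L$ and volume $A$, this constant exceeds $x$ with probability $\exp(-A^2x^2/6L)$. More generally, we identify the convex minorant of the isoperimetric profile. It is a broken line whose vertices are explicit functions of independent exponential and Gaussian variables. We solve the same problem for loops that surround the hull of radius $r$ in the Brownian plane. The least length of such a loop follows a Gamma distribution, and the least length needed to surround the hull with excess volume $\ve$ is equivalent to $\sqrt{8Z_r^3/3\ve}$, where $Z_r$ is the boundary length introduced by Curien and Le Gall. Finally, we show that the Cheeger constant has the same limit law for bipartite maps with arbitrary face degrees, whether or not their scaling limit is Brownian. The proofs rest on an exploration of planar maps by minimal cuts, whose transition probabilities we find exactly.
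\end{abstract}

\section{Introduction}

The Brownian map \cite{LG13,Mie}, the Brownian disk \cite{BM} and the Brownian plane \cite{CLG1} are the scaling limits of large random planar maps with the topology of the sphere, the disk and the plane. Some of their statistics are known exactly. Examples are the mutual distances of three points \cite{BG1}, the volumes of the Voronoi cells of two points \cite{Gui}, and the boundary lengths and volumes of hulls in the Brownian plane, which were computed by Curien and Le Gall \cite{CLG2}. These quantities are defined in terms of distances to a few marked points, and this is the information carried by the usual encodings of maps. The purpose of the present paper is to obtain exact laws for a problem of another kind, in which one optimizes over all curves: how short can a curve be if it has to enclose a given volume?

The study of isoperimetry in random maps goes back to Krikun \cite{Kri}. He constructed cycles of length of order $r$ that separate the ball of radius $r$ from infinity in the uniform infinite planar quadrangulation, and conjectured that this order is optimal. Le Gall and Leh\'ericy \cite{LGL} proved the conjecture and deduced isoperimetric inequalities. Riera \cite{Rie} then found an integral test for the isoperimetric inequalities that hold in the Brownian plane. These results give orders of magnitude. To our knowledge, no exact law was known for an optimization problem that sets length against enclosed volume.

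Let $\D$ be the Brownian disk with perimeter $L$ and volume $A$, and write $|U|$ for the volume of a subset $U$. A \emph{loop} is a continuous closed curve. We denote the length of a loop $\gamma$ by $\len(\gamma)$, and the set of points around which $\gamma$ has a nonzero winding number by $\In(\gamma)$. The \emph{Cheeger constant} of $\D$ is
$$h(\D)=\inf\Big\{\frac{\len(\gamma)}{|\In(\gamma)|}:\ \gamma\text{ is a loop in }\D,\ |\In(\gamma)|>0\Big\}.$$

\begin{theorem}\label{cheeger}
For every $x\geq0$,
$$\P(h(\D)>x)=\exp\Big(-\frac{A^2x^2}{6L}\Big).$$
The infimum is attained. The largest volume enclosed by an optimal loop is independent of $h(\D)$, and is distributed as $A^2G^2/(L^2+AG^2)$, where $G$ is a standard Gaussian variable.
\end{theorem}

This theorem describes the first step of an explicit process. If $\Gamma$ is a finite, possibly empty, family of loops, let $\len(\Gamma)$ be the sum of their lengths and let $\In(\Gamma)$ be the union of the sets $\In(\gamma)$, $\gamma\in\Gamma$. The \emph{isoperimetric profile} of $\D$ is
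$$\ii(v)=\inf\{\len(\Gamma):|\In(\Gamma)|\geq v\},\qquad 0\leq v<A.$$
Let $E_1,E_2,\ldots$ be exponential variables with mean $1$ and let $G_1,G_2,\ldots$ be standard Gaussian variables, all independent. For $k\geq0$, define
\begin{equation}\label{seq}
\begin{aligned}
S_k&=\sqrt{6L\,(E_1+\cdots+E_k)},&\qquad \frac1{V_k}&=\frac1A+\frac{G_1^2+\cdots+G_k^2}{L^2},\\
\Lambda_k&=\sum_{i=1}^k\frac{S_i-S_{i-1}}{V_{i-1}},& P_k&=S_k-\Lambda_kV_k.
\end{aligned}
\end{equation}

\begin{theorem}\label{profile}
The greatest convex minorant of $\ii$ is distributed as the broken line with vertices $(A-V_k,P_k)$, $k\geq0$, whose successive slopes are $\Lambda_1<\Lambda_2<\cdots$. Almost surely, for every $k$, the vertex of index $k$ lies on the graph of $\ii$, and the corresponding infimum is attained by a family of at most $k$ loops.
\end{theorem}

The differences $V_{k-1}-V_k$ are the jumps, listed in size-biased order, of a stable subordinator of index $1/2$ conditioned on its terminal value. The same sequence appears in the additive coalescent \cite{AP}. The boundary of $\D$ is a fractal curve, so that enclosing almost all the volume requires long loops. Theorem \ref{profile} gives the exact cost.

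\begin{corollary}\label{sharp}
Almost surely, $\sqrt\ve\;\ii(A-\ve)\longrightarrow\sqrt{8/3}\;L^{3/2}$ as $\ve\to0$.
\end{corollary}

We now turn to the Brownian plane $\pp$. Let $B_r$ be the closed ball of radius $r$ centered at the root, let $U_r$ be the unbounded component of its complement, and let $B_r^\bullet=\pp\setminus U_r$ be the hull. By \cite[Propositions 1.1 and 1.2]{CLG2}, the limit
$$Z_r=\lim_{\ve\to0}\ve^{-2}\,|U_r\cap B_{r+\ve}|$$
exists in probability, and has the Gamma distribution with parameter $3/2$ and mean $r^2$. If $\Gamma$ is a finite family of loops in $U_r$, its \emph{collar} $\Col(\Gamma)$ is the set of points of $U_r$ around which every loop of $\Gamma$ winds as many times as it does around the root. For a simple loop surrounding the hull, this is the region between the hull and the loop. We set
$$\jj_r(v)=\inf\{\len(\Gamma):|\Col(\Gamma)|\leq v\},\qquad v>0.$$
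We also let $\mathcal L_r$ be the infimum of the lengths of the loops in $U_r$ that wind around the root.

\begin{theorem}\label{plane}
Let $r>0$, and take $A=\infty$ in \eqref{seq}. Conditionally on $Z_r=L$, the greatest convex minorant of $\jj_r$ is distributed as the function that interpolates linearly between the points $(V_k,P_k)$, $k\geq1$, and is constant on $[V_1,\infty)$. Furthermore, for every $x\geq0$,
$$\P(\mathcal L_r>x\mid Z_r)=\exp\Big(-\frac{x^2}{6Z_r}\Big),\qquad \P(\mathcal L_r>x)=\Big(1+\frac xr\Big)e^{-x/r},$$
and, almost surely,
$$\lim_{\ve\to0}\sqrt\ve\;\jj_r(\ve)=\sqrt{8/3}\;Z_r^{3/2}.$$
\end{theorem}

The last formula expresses the generalized length $Z_r$ in terms of the lengths of rectifiable curves. Its right-hand side is the branching mechanism found in \cite{CLG2}, evaluated at $Z_r$. The variable $\mathcal L_r$ is the continuous version of the quantity in Krikun's conjecture, and its tails were estimated in \cite{Rie}. Its definition involves no volume, and its law is closely related to the enumeration of annular maps in \cite{BF1,BGM}. Shortest separating loops through a prescribed point were studied in \cite{BG2}.

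Our last result shows that the law in Theorem \ref{cheeger} is more universal than the Brownian disk itself. If $R$ is a set of faces of a planar map, let $\vol(R)$ be the sum of their degrees and let $\partial R$ be the set of edges with exactly one side in $R$. For a map $M$ with a distinguished outer face, $\vol(M)$ is the sum of the degrees of the inner faces, and $h(M)$ is the minimum of $\#\partial R/\vol(R)$ over nonempty sets $R$ of inner faces.

\begin{theorem}\label{universal}
For every $n$, prescribe $n$ even degrees, all at least $4$ and otherwise arbitrary. Let $M_n$ be uniform among rooted planar maps with $n$ inner faces of these degrees and an outer face of degree $2p_n$. If $p_n\to\infty$ and $p_n=o(n^{2/3})$, then, for every $x\geq0$,
$$\P\big(\vol(M_n)\,h(M_n)>2x\sqrt{p_n}\big)\longrightarrow e^{-x^2}.$$
\end{theorem}

This covers maps with macroscopic faces, which do not converge to a Brownian surface \cite{Mar}. Note that the normalization does not involve the variance of the degrees.

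Let us describe the method. The convex minorant of $\ii$ is determined by the function
\begin{equation}\label{Psi}
\Psi(\lambda)=\inf_\Gamma\big\{\len(\Gamma)+\lambda\,(A-|\In(\Gamma)|)\big\},\qquad\lambda\geq0,
\end{equation}
which is the value of a minimal cut. In a discrete map, we replace the volume by a random sample of edges. Each of them tries to send two units of flow to the outer face through the dual map, whose edges have capacity one. We insert these sources one at a time and discard those that cannot be served, as in the greedy algorithm for a matroid. Every region whose boundary becomes saturated is turned into a hole. The remaining map stays uniformly distributed, and we can compute the law of each step (Proposition \ref{transition}).

The computation uses a bijection for maps in which every cycle is longer than the total charge of the faces that it encloses. Constraints of this type were introduced by Bernardi and Fusy \cite{BF2}, who encoded them by mobiles, and our holes are relatives of the tight boundaries of Bouttier, Guitter and Miermont \cite{BGM}. We give a self-contained version suited to our needs. It combines the classical reduction of planar flows to shortest paths \cite{MN} with a closure in the spirit of Schaeffer \cite{Sch}.

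Section 2 gathers preliminaries about Brownian surfaces, winding numbers and random forests. Section 3 contains the bijection and the exploration. Theorems \ref{cheeger}, \ref{profile} and \ref{plane} and Corollary \ref{sharp} are proved in Section 4, and Theorem \ref{universal} is proved in Section 5.

\section{Preliminaries}

All maps are planar and all faces have even degree. Each edge has two sides, and a map is rooted by marking one side. Unless otherwise stated, the face containing this side is the outer face. Its boundary need not be simple. We write $(x)_j=x(x-1)\cdots(x-j+1)$, with $(x)_0=1$ and $(x)_{-1}=1/(x+1)$. The letter $C$ denotes absolute constants.

\subsection{Brownian surfaces}\label{surfaces}

We will use the following known results.

\smallskip\noindent\textbf{(F1)} The Brownian disk is a compact geodesic space homeomorphic to the closed unit disk, and its boundary is parametrized by a simple loop $\beta$ \cite{Bet,BM}. Multiplying distances by $c$ and volumes by $c^4$ changes the parameters $(L,A)$ into $(c^2L,c^4A)$. Almost surely, the boundary has zero volume, and the volume of balls of radius $\ve$ is $O(\ve^3)$ uniformly in the center \cite[Section 3]{GM2}. In particular, every rectifiable curve has zero volume.

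\smallskip\noindent\textbf{(F2)} Let $Q_n$ be a uniform rooted quadrangulation with $n$ inner faces and outer degree $2p_n$, where $p_n\sim L\sqrt{2n}$. View it as a metric graph whose edges have length
$$c_n=\Big(\frac9{8n}\Big)^{1/4},$$
and equip it with the uniform probability measure $\mu_n$ on midpoints of edges and with the contour $\beta_n$ of its outer face. Then $Q_n$ converges in distribution to the Brownian disk with parameters $(L,1)$ in the Gromov--Hausdorff--Prokhorov--uniform topology; see \cite{BM} and \cite[Theorem 4.1]{GM1}. (The measure used in \cite{GM1} weights vertices by their degrees, which makes no difference.) Convergence in this topology means that the spaces can be embedded isometrically in one compact metric space, where the sets converge in the Hausdorff sense, the measures converge weakly and the curves converge uniformly.

\smallskip\noindent\textbf{(F3)} Let $\bm$ be the Brownian map under the excursion measure $\mathbb N_0$ of the Brownian snake, rooted at the point with minimal label. It is homeomorphic to the sphere \cite{LGP}. Every connected component $U$ of the complement of the ball of radius $r$ has a boundary length, which is the limit of $\ve^{-2}$ times the volume of the set of points of $U$ within distance $\ve$ of $\partial U$. The intrinsic metric of $U$ extends continuously to its closure. Conditionally on their boundary lengths and volumes, the closures of the components are independent Brownian disks with these parameters \cite[Theorem 3]{LG19}.

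\smallskip\noindent\textbf{(F4)} The Brownian plane is homeomorphic to $\mathbb R^2$ and has infinite volume \cite{CLG1}. Let $\bm_v$ be distributed as $\bm$ under $\mathbb N_0(\,\cdot\mid|\bm|>v)$. For every fixed $s$, one can couple $\bm_v$ and $\pp$ so that their balls of radius $s$ are isometric with a probability that tends to $1$ as $v\to\infty$. This follows by scaling from the proof of \cite[Theorem 3.4]{CLG2}. The isometry constructed there comes from an identification of the coding trees, and preserves roots and volumes.

\subsection{Winding numbers}

We draw $Q_n$ in the plane with its outer face unbounded, so that $\In(\Gamma)$ also makes sense for loops in $Q_n$. The next lemma is deterministic.

\begin{lemma}\label{winding}
Suppose that $Q_n$ converges to $\D$ inside a compact metric space, as in {\rm(F2)}. Let $\nu_n$ be probability measures on $Q_n$ that converge weakly to the volume measure of $\D$. Let $\Gamma_n$ be families of a fixed number of loops in $Q_n$, converging uniformly to a family $\Gamma$ of rectifiable loops. Then $\nu_n(\In(\Gamma_n))\to|\In(\Gamma)|$, and the $\nu_n$-measure of the range of $\Gamma_n$ tends to $0$.
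\end{lemma}

\begin{proof}
The range of $\Gamma$ and the boundary of $\D$ are closed sets of zero volume. This gives the second assertion, and reduces the first one to the following claim. If $\gamma_n\to\gamma$ uniformly, and if $x_n\in Q_n$ converges to a point $x$ lying neither on $\gamma$ nor on $\beta$, then for large $n$ the winding number of $\gamma_n$ around $x_n$ equals, up to sign, the winding number $w$ of $\gamma$ around $x$.

Choose a homotopy from $\gamma$ to $\beta^{\pm w}$ in $\D\setminus\{x\}$, and let $H$ be its compact range. Choose also two paths from $x$ to the boundary that meet only at $x$. There is $\ve>0$ such that every point of $H$ is at distance greater than $3\ve$ from one of the two paths. Since $Q_n$ is geodesic, for large $n$ the $\ve$-neighborhood of each path contains a path of $Q_n$ from $x_n$ to $\beta_n$. A loop of $Q_n$ that stays within distance $2\ve$ of some point of $H$ misses one of the latter paths, and therefore has winding number $0$ around $x_n$.

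Now draw a grid on the cylinder that parametrizes the homotopy, so fine that the image of every cell has diameter less than $\ve/2$. Send each vertex of the grid to a point of $Q_n$ close to its image. Send the edges of the two boundary circles to the corresponding arcs of $\gamma_n$ and of $\beta_n^{\pm w}$, and all other edges to geodesics. For large $n$, the boundary of every cell becomes a loop with winding number $0$ around $x_n$. Summing over cells, we find that $\gamma_n$ and $\beta_n^{\pm w}$ have the same winding number around $x_n$. That of $\beta_n$ is $\pm1$, and the claim follows.
\end{proof}

\subsection{Random forests}

Let $\ff$ be a finite set, each element $f$ of which carries an integer $d_f\geq2$. For $\aa\subset\ff$, set
$$D(\aa)=\sum_{f\in\aa}d_f,\qquad X(\aa)=\sum_{f\in\aa}(d_f-1),$$
so that $\#\aa\leq X(\aa)\leq D(\aa)\leq2X(\aa)$. A \emph{$(q,\ff)$-forest} is a sequence of $q$ plane trees whose internal nodes are labeled bijectively by $\ff$, the node $f$ having $d_f$ children. It has $D(\ff)+q$ nodes, of which $X(\ff)+q$ are leaves. By the cycle lemma, the number of such forests is
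$$F(q,\ff)=q\,\frac{(D(\ff)+q-1)!}{(X(\ff)+q)!},$$
with the convention $F(0,\varnothing)=1$. For $q\geq1$, the set of internal nodes of the first two trees of a uniform $(q+1,\ff)$-forest has law
$$\pi_{q,\ff}(\aa)=\frac{F(2,\aa)\,F(q-1,\ff\setminus\aa)}{F(q+1,\ff)}.$$
By symmetry, each $f$ belongs to this set with probability $2/(q+1)$. If $\ff\neq\varnothing$, we thus define another probability measure by
$$\widehat\pi_{q,\ff}(\aa)=\frac{(q+1)X(\aa)}{2X(\ff)}\,\pi_{q,\ff}(\aa).$$

\begin{lemma}\label{forest}
Let $\aa$ have law $\widehat\pi_{q,\ff}$, and write $m=\#\ff$.

{\rm(i)} If $q\to\infty$ and $q^{3/2}/m\to0$, then, in probability,
$$\sqrt q\;\frac{X(\aa)}{X(\ff)}\longrightarrow\infty,\qquad \frac{X(\aa)/X(\ff)}{D(\aa)/D(\ff)}\longrightarrow1.$$

{\rm(ii)} If all $d_f$ are equal to $2$, $m\to\infty$ and $q^2/2m\to z\in(0,\infty)$, then $\frac{q^2}2\big(\frac1{m-\#\aa}-\frac1m\big)$ converges in distribution to $G_1^2$.
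\end{lemma}

\begin{proof}
(i) Put $N=D(\ff)+q+1$, so that eventually $N/3\leq X(\ff)\leq N$. Arrange the $m$ internal nodes and $N-m$ leaves in uniform random order, give each of them a value equal to its number of children minus one, and let $\Sigma_s$ be the sum of the first $s$ values. For $s\leq N/2$, the cycle lemma gives
$$\pi_{q,\ff}(D(\aa)+2=s)=\frac2s\cdot\frac{q-1}{N-s}\cdot\frac N{q+1}\;\P(\Sigma_s=-2)\leq\frac4s\,\P(\Sigma_s=-2).$$
Let $Y$ be the number of $i\leq s$ such that exactly one of the positions $i$ and $s+i$ holds a leaf. Condition on the unordered contents of these $s$ pairs of positions. The Erd\H os--Littlewood--Offord inequality then yields $\P(\Sigma_s=-2)\leq\E[(1+Y)^{-1/2}]$. A given pair is counted in $Y$ with probability $\theta=\frac{2m(N-m)}{N(N-1)}\geq m/N$, and two given pairs are both counted with probability at most $\theta^2(1+C/N)$. Hence $\operatorname{Var}Y\leq C\,\E Y$, and Chebyshev's inequality shows that $\P(\Sigma_s=-2)\leq C\sqrt{N/sm}$. For every fixed $u>0$, we get
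$$\widehat\pi_{q,\ff}\Big(D(\aa)+2\leq\frac{uN}{\sqrt q}\Big)\leq\frac{Cq}N\sum_{s\leq uN/\sqrt q}\sqrt{\frac N{sm}}\leq C\sqrt{\frac{u\,q^{3/2}}m}\longrightarrow0.$$
This proves the first convergence, and shows that $D(\aa)\geq N^{2/3}$ with high probability.

The depth-first list of the nodes of a uniform forest can be obtained as a cyclic shift of the uniform arrangement. By Hoeffding's inequality, outside an event of probability $o(1/N)$, the proportion of leaves in every cyclic interval of length at least $N^{2/3}$ is within $N^{-1/4}$ of the overall proportion. The first two trees form such an interval, with $D(\aa)+2$ nodes and $X(\aa)+2$ leaves. Since $\widehat\pi_{q,\ff}\leq N\pi_{q,\ff}$, the second convergence follows.

(ii) Here $\pi_{q,\ff}(\#\aa=a)=b(2,a)\,b(q-1,m-a)/b(q+1,m)$, where
$$b(q,m)=\frac q{2m+q}\binom{2m+q}m\sim2^{2m+q}\,\frac q{2\sqrt\pi\,m^{3/2}}\,e^{-q^2/4m}$$
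when $m\to\infty$ and $q=O(\sqrt m)$. If $a/m\to x\in(0,1)$, it follows that
$$m\,\widehat\pi_{q,\ff}(\#\aa=a)\longrightarrow\sqrt{\frac z{2\pi x(1-x)^3}}\;\exp\Big(-\frac{zx}{2(1-x)}\Big).$$
The limit is the density of $G_1^2/(z+G_1^2)$, and we conclude by Scheff\'e's lemma.
\end{proof}

\section{An exploration by minimal cuts}

A set of faces is called \emph{connected} if it is connected in the dual map. Recall that the simple cycles of a map are exactly the sets $\partial R$ such that $R$ and its complement are nonempty and connected.

\subsection{A bijection}

Consider a finite set of labeled polygons, each with an even number of sides. One of them, $f_0$, has a marked side, and the others are viewed up to rotation. We are given even integers $\sigma_f$, whose sum over all polygons is $0$, and real numbers $\eta_f$ for $f\neq f_0$. Writing $\sigma(R)$ and $\eta(R)$ for sums over $R$, we assume that $0<|\eta(R)|<1$ for every nonempty set $R$ that does not contain $f_0$. The numbers $\eta_f$ will serve to choose between strict and weak inequalities.

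Glue the polygons side to side according to a tree rooted at $f_0$. The result is a disk, whose boundary is made of the unglued sides. For $f\neq f_0$, let $e_f$ be the side of $f$ that is glued to its parent, and let $R_f$ consist of $f$ and its descendants. A \emph{signed tree} is such a gluing together with a sign $\pm1$ on every side, such that:
\begin{enumerate}
\item[(a)] two sides that are glued together have opposite signs;
\item[(b)] the signs of the sides of $f$ add up to $\sigma_f$, for every $f$;
\item[(c)] the sign of $e_f$ is opposite to that of $\eta(R_f)$, for every $f\neq f_0$.
\end{enumerate}

\begin{proposition}\label{bij}
Signed trees are in bijection with pairs $(M,v)$, where $M$ is a map with the given faces, rooted at the marked side of $f_0$ and such that
\begin{equation}\label{cut}
|\sigma(R)+\eta(R)|\leq\#\partial R\quad\text{for every set $R$ of faces with }f_0\notin R,
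\end{equation}
and $v$ is a vertex of $M$.
\end{proposition}

\begin{proof}
Let $M$ be any rooted map with the given faces, and let $v$ be a vertex. We identify a side with the oriented edge that has it on its left. Call \emph{flow} an antisymmetric function on oriented edges whose sum around every face $f\neq f_0$ is $\sigma_f+\eta_f$. Two flows differ by the gradient of a function on vertices. For every spanning tree $T$, there is a unique flow $\phi_T$ that equals $1$ on the edges of $T$ oriented away from $v$. Its other values are found recursively, starting from the leaves of the dual spanning tree. Say that $T$ is \emph{good} if $|\phi_T|\leq1$.

We claim that there is exactly one good tree if \eqref{cut} holds, and none otherwise. If $T$ is good, summing $\phi_T$ around the faces of $R$ gives \eqref{cut}. Conversely, assume \eqref{cut}, fix a flow $\phi$, and give the oriented edge $e$ the cost $1-\phi(e)$. Going back and forth along an edge costs $2$. An oriented simple cycle costs $\#\partial R\pm(\sigma(R)+\eta(R))$ for some nonempty $R$ not containing $f_0$. This is nonnegative and is not an integer, hence is positive. We can thus define the least cost $u(x)$ of a path from $v$ to $x$. We have $\phi+\nabla u\leq1$, with equality along a tree of cheapest paths from $v$, and this tree is good.

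If $T$ is any good tree, write $\phi_T=\phi+\nabla u'$ with $u'(v)=0$. Then $\nabla u'\leq1-\phi$, with equality along $T$, which forces $u'=u$. The edges on which $\phi+\nabla u$ is an integer therefore contain every good tree. They contain no cycle, because $\eta(R)$ is never an integer. This proves the claim.

Next, cut $M$ along an arbitrary spanning tree $T$. We get a tree-like gluing of the polygons, whose unglued sides carry the signs $\phi_T=\pm1$. Read around the boundary of the disk, these signs are the increments of the distance to $v$ along the contour of $T$, and their sum is $0$. Conversely, a cyclic word of signs with sum $0$ is the contour of a unique plane tree with a distinguished vertex. So triples $(M,v,T)$ are in bijection with tree-like gluings whose unglued sides carry signs with sum $0$.

There is a unique way of assigning integers to the glued sides so that (a) and (b) hold. Let $k_f$ be the integer assigned to $e_f$. It is odd, since the polygons of $R_f$ have an odd number of unglued sides. Summing over $R_f$ shows that $\phi_T(e_f)=k_f+\eta(R_f)$. Thus $T$ is good if and only if $k_f=-\operatorname{sgn}\eta(R_f)$ for all $f\neq f_0$, which is (c).
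\end{proof}

\subsection{Maps with holes}

We now consider rooted maps whose inner faces are labeled and are of two kinds. \emph{Ordinary faces} have degrees $2d_f\geq4$, and \emph{holes} have degrees $2\ell_i\geq2$. For a set $R$ of inner faces, let $\ell(R)$ be the sum of the $\ell_i$ over the holes in $R$, and define the \emph{slack} of $R$ by
$$s(R)=\tfrac12\,\#\partial R-\ell(R).$$
This is an integer. It is additive over the connected components of $R$, and it is submodular:
\begin{equation}\label{submod}
s(R\cup R')+s(R\cap R')\leq s(R)+s(R').
\end{equation}
The map is \emph{admissible} if $s(R)\geq0$ for every $R$. It is \emph{reduced} if, in addition, $s(R)>0$ whenever $R$ contains an ordinary face. A map without holes is reduced.

Admissible maps have three elementary properties. First, no edge has both sides in holes, since the set of all holes has nonnegative slack. Secondly, by \eqref{submod}, a union of sets with zero slack has zero slack. Thirdly, a nonempty connected set with zero slack, and in particular a hole, is bounded by a simple cycle. Indeed, if its complement had a component not containing the outer face, adding this component would make the slack negative.

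For a set $\ff$ of ordinary faces, put $w(\ff)=\prod_{f\in\ff}\binom{2d_f-1}{d_f}$.

\begin{lemma}\label{reduced}
Let $j\geq0$ and $k=\ell_1+\cdots+\ell_j\leq p$. The number of reduced maps with outer degree $2p$, ordinary faces $\ff$ and holes of degrees $2\ell_1,\ldots,2\ell_j$ is
$$\binom{2p}{p+k}\,w(\ff)\,F(p-k,\ff)\;\big(X(\ff)+p+k\big)_{j-1}.$$
\end{lemma}

\begin{proof}
Apply Proposition \ref{bij} with $f_0$ the outer face and $\sigma_{f_0}=-2k$. Take $(\sigma_f,\eta_f)=(0,\ve)$ for an ordinary face and $(2\ell_i,-\ve^2)$ for the hole $i$, where $\ve>0$ is small. Then \eqref{cut} says exactly that the map is reduced.

In a signed tree, all sides of a hole have sign $+$. By (c), a hole has no ordinary descendant, and by (a) two holes cannot be glued together. So the holes are leaves, attached to sides with sign $-$. An ordinary face $f$ has $\eta(R_f)>0$. It is thus attached to a side with sign $+$, and its sides other than $e_f$ carry $d_f$ signs $+$ and $d_f-1$ signs $-$. The outer face carries $p-k$ signs $+$ and $p+k$ signs $-$.

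A signed tree therefore consists of an arrangement of the signs, a $(p-k,\ff)$-forest, and an injection of the holes into the $X(\ff)+p+k$ remaining sides with sign $-$. It only remains to divide by the number of vertices of the map, which is $X(\ff)+p+k-j+1$ by Euler's formula.
\end{proof}

We next count the pieces that the exploration will remove. Let $\aa$ be a set of ordinary faces, let $I$ be a set of holes, and put $\ell=\ell(I)+1$. A \emph{patch} of type $(\aa,I)$ is an admissible map with the following properties. Its inner faces are those of $\aa$ and $I$, together with one more hole $\delta$ of degree $2$. Its outer face is bounded by a simple cycle of length $2\ell$. Finally, $s(R)>0$ whenever $R$ contains an ordinary face and does not contain $\delta$.

\begin{lemma}\label{patch}
The number of patches of type $(\aa,I)$ is $\ell\;w(\aa)\,F(2,\aa)\,(X(\aa))_{\#I}$.
\end{lemma}

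\begin{proof}
Apply Proposition \ref{bij} with $f_0=\delta$ and $\sigma_\delta=2$. Keep the previous values on $\aa$ and $I$, and give the outer face $o$ the values $(-2\ell,\ve^3)$.

We first check that \eqref{cut} characterizes patches. If $R$ contains neither $\delta$ nor $o$, it says that $s(R)\geq0$, with strict inequality if $R$ contains an ordinary face. If $R$ contains $o$ but not $\delta$, its complement $R'$ is a set of inner faces containing $\delta$, and \eqref{cut} reads $2s(R')\geq-\eta(R)$. This says that $s(R')\geq0$, with strict inequality if $R=\{o\}\cup H$ for a nonempty $H\subset I$.

In an admissible map with the given degrees, the set of all inner faces has zero slack and no edge has both sides in $o$. For $R=\{o\}\cup H$, it follows that $s(R')$ is the number of edges of the holes of $H$ that are not incident to $o$. The last strict inequalities thus mean that no hole of $I$ has all its edges incident to $o$. This holds if the set of inner faces is connected. If this set is not connected, all its components have zero slack. A component avoiding $\delta$ then has no ordinary face, so it is a single hole, all of whose edges are incident to $o$. The strict inequalities in question are therefore equivalent to the boundary of $o$ being simple, as required.

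We now count signed trees. Holes of $I$ have only signs $+$, so they have no ordinary descendant and are not glued to one another. The face $o$ has only signs $-$, so $\eta(R_o)>0$. Each child $f$ of $o$ would have $\eta(R_f)<0$, hence $\eta(R_f)\leq-\ve^2$, and this would give $\eta(R_o)<0$. So $o$ is a leaf. Both sides of $\delta$ have sign $+$.

Consequently, a signed tree is built by choosing the signs of the ordinary faces and a $(2,\aa)$-forest, then attaching the holes of $I$ to distinct sides among the $X(\aa)$ available sides with sign $-$, and finally attaching $o$ to any remaining side with sign $+$. All these choices satisfy (a), (b) and (c). The number of possibilities for $o$ is
$$X(\aa)+2+\sum_{i\in I}(2\ell_i-1)=X(\aa)+2\ell-\#I,$$
which is also the number of vertices of the map. There are thus $w(\aa)F(2,\aa)(X(\aa))_{\#I}$ patches rooted at a side of $\delta$. Moving the root to the outer face multiplies this number by $2\ell/2$.
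\end{proof}

Call an edge \emph{free} if it is not incident to a hole. The maps of Lemma \ref{reduced} have $D(\ff)+p-k$ free edges. Let $M$ be a reduced map and let $e$ be a free edge. Open $e$ into a hole $\delta$ of degree $2$, and write $M^+$ for the resulting map and $s^+$ for its slack. For every set $R$ of inner faces of $M$,
\begin{equation}\label{open}
\begin{cases}
s^+(R\cup\{\delta\})=s(R)-1\ \text{ and }\ s^+(R)\geq s(R)&\text{if $e$ is incident to a face of $R$},\\
s^+(R\cup\{\delta\})=s^+(R)=s(R)&\text{otherwise}.
\end{cases}
\end{equation}
In the first case $R$ contains an ordinary face, so that $s(R)\geq1$. Hence $M^+$ is admissible. Consider the largest set with zero slack in $M^+$, and let $R_\delta$ be its connected component containing $\delta$. By \eqref{open}, the other components contain no ordinary face. Cut $M^+$ along the simple cycle $\partial R_\delta$. The inside is a patch. The outside, in which $R_\delta$ is replaced by a single new hole, is a reduced map $M'$. We root the patch at a side determined by $M'$ according to any fixed rule.

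\begin{lemma}\label{step}
Fix the outer degree, the ordinary faces and the holes of $M$. The preceding construction is a bijection from the set of pairs $(M,e)$ onto the disjoint union, over sets $\aa$ of ordinary faces and sets $I$ of holes, of the sets of pairs formed by
\begin{itemize}
\item a patch of type $(\aa,I)$, and
\item a reduced map $M'$ whose faces are those of $M$, with $\aa$ and $I$ replaced by one hole of degree $2\ell(I)+2$.
\end{itemize}
\end{lemma}

\begin{proof}
Glue a patch into the new hole of a reduced map $M'$. Call the result $M^+$, and let $R_\delta$ be the set of inner faces of the patch. Since $s^+(R_\delta)=0$, \eqref{submod} gives
\begin{equation}\label{glue}
s^+(R)\geq s^+(R\cup R_\delta)+s^+(R\cap R_\delta).
\end{equation}
The first term on the right is a slack in $M'$, and the second is a slack in the patch. So $M^+$ is admissible. Moreover, $s^+(R)>0$ if $R$ contains an ordinary face outside $R_\delta$, and also if $R$ contains an ordinary face of $R_\delta$ but not $\delta$. In particular, the largest set with zero slack consists of $R_\delta$ and the other holes, and $R_\delta$ is one of its components. Closing $\delta$ produces a map $M$ with a free edge $e$, and \eqref{open} shows that $M$ is reduced. This construction is inverse to the preceding one.
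\end{proof}

\subsection{The exploration}

Let $M$ be uniform among rooted maps with outer degree $2p$, a given set $\ff_0$ of ordinary faces and no hole. Let $e_1,e_2,\ldots$ be independent uniform edges of $M$, which we call \emph{draws}. We construct reduced maps $M^{(0)}=M,M^{(1)},\ldots,M^{(p)}$, whose free edges form decreasing sets of edges of $M$. Suppose that the current map is $M^{(k)}$. If the next draw is not free in $M^{(k)}$, it is \emph{rejected}. Otherwise it is \emph{accepted}, and we perform a \emph{step}: we apply the construction of Lemma \ref{step} to get $M^{(k+1)}$.

Let $K(t)$ be the number of accepted draws among $e_1,\ldots,e_t$, and let $\ff_k$ be the set of ordinary faces of $M^{(k)}$. The half-degrees of the holes of $M^{(k)}$ add up to $k$.

By gluing the patches back into $M^{(k)}$ in reverse order, we obtain the map $M$ in which the $k$ accepted edges have been opened. A hole of degree $2\ell$ of $M^{(k)}$ corresponds to a region of this map that is bounded by a simple cycle and contains exactly $\ell$ opened edges. When these edges are closed, the cycle becomes a closed walk with $2\ell$ steps in $M$, which we call the \emph{contour} of the hole. Every edge of $M$ that belongs to a patch contained in this region either lies on the contour or has winding number $\pm1$ with respect to it.

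\begin{lemma}\label{rank}
For every set $R$ of inner faces of $M$, at most $\frac12\#\partial R$ accepted draws are incident to a face of $R$.
\end{lemma}

\begin{proof}
By \eqref{glue}, gluing a patch into a hole preserves admissibility. So the map $M$ with its accepted edges opened is admissible. Add to $R$ the holes coming from the accepted edges incident to $R$. This does not change the size of the boundary, and the resulting set has nonnegative slack.
\end{proof}

The \emph{type} of a step is the type $(\aa,I)$ of its patch. Below, ``the past'' refers to the types and times of the preceding steps, and not to the map $M$.

\begin{proposition}\label{transition}
Let $k<p$. Conditionally on the past, $M^{(k)}$ is uniform among reduced maps with its faces. Suppose that it has $j$ holes, and put $q=p-k$ and $W=X(\ff_k)+p+k+1$. Then step $k+1$ has type $(\aa,I)$ with a probability proportional to
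\begin{equation}\label{law}
(1+\ell(I))\;\pi_{q,\ff_k}(\aa)\;\chi_\aa(I),\qquad\text{where }\ \chi_\aa(I)=\frac{(X(\aa))_{\#I}\,(W-X(\aa))_{j-\#I}}{(W)_j}.
\end{equation}
The number of draws needed for this step is independent of its type, and is geometric with parameter $(D(\ff_k)+q)/(D(\ff_0)+p)$.
\end{proposition}

\begin{proof}
We argue by induction on $k$. The number of free edges is determined by the past. This gives the last assertion, and shows that the pair formed by $M^{(k)}$ and the accepted edge is uniform. By Lemma \ref{step}, $M^{(k+1)}$ is uniform given the type of the step. By Lemmas \ref{reduced} and \ref{patch}, the number of pairs that lead to the type $(\aa,I)$ is
$$\binom{2p}{p+k+1}\,w(\ff_k)\;F(q-1,\ff_k\setminus\aa)\,(W-X(\aa))_{j-\#I}\cdot(1+\ell(I))\,F(2,\aa)\,(X(\aa))_{\#I},$$
which is proportional to \eqref{law}.
\end{proof}

The measure $\chi_\aa$ is the law of the set of holes that a uniform injection into $\{1,\ldots,W\}$ sends to $\{1,\ldots,X(\aa)\}$. Under $\chi_\aa$, the variable $\ell(I)$ thus has mean $y=kX(\aa)/W$ and variance at most $y\max_i\ell_i$.

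We split \eqref{law} according to the two terms of $1+\ell(I)$. Using extra randomness, declare a step of type $(\aa,I)$ to be \emph{major} with probability $\ell(I)/(1+\ell(I))$, and \emph{minor} otherwise. Given the past, step $k+1$ is then major with probability
\begin{equation}\label{theta}
\frac{2kX(\ff_k)}{(q+1)W+2kX(\ff_k)}.
\end{equation}
For a minor step, $\aa$ has law $\pi_{q,\ff_k}$, and $I$ has law $\chi_\aa$ given $\aa$. For a major step, $\aa$ has law $\widehat\pi_{q,\ff_k}$, and the conditional law of $I$ is $\chi_\aa$ biased by $\ell(I)$.

\begin{lemma}\label{minor}
Suppose that $\#\ff_0=n$, $p\to\infty$ and $p=o(n^{2/3})$. Fix $T>0$ and $\alpha\in(0,1)$. Stop the exploration after $\lfloor T\sqrt p\rfloor$ steps, or as soon as $\#\ff_k<\alpha n$. The following properties hold for the stopped exploration.

{\rm(i)} Step $k+1$ is major with conditional probability $(2+o(1))k/p$, uniformly.

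{\rm(ii)} The sum of $\ell(I)$ over minor steps is tight. The sums of $\#\aa$ and of $D(\aa)+1$ over minor steps are respectively $o(n)$ and $o(D(\ff_0)/\sqrt p)$, in probability.

{\rm(iii)} With a probability tending to $1$, none of the first $T\sqrt p$ draws falls on an edge that has ceased to be free at an earlier minor step.
\end{lemma}

\begin{proof}
We have $q\sim p$ and $X(\ff_k)\geq\alpha n$, so that $W\sim X(\ff_k)$, and (i) follows from \eqref{theta}. At a minor step, the mean of $\ell(I)$ is at most $2k/(q+1)$ and the mean of $\#\aa$ is at most $2n/(q+1)$. This gives the first two assertions of (ii).

Fix $u>0$ and put $x_k=uX(\ff_k)/\sqrt p$. By Markov's inequality, $\pi_{q,\ff_k}(X(\aa)>x_k)\leq3/(u\sqrt p)$ for large $n$. So the probability that $X(\aa)>x_k$ at some minor step is at most $3T/u$. On the other hand, by Lemma \ref{forest}(i),
$$\sum_{\aa:\,X(\aa)\leq x_k}X(\aa)\,\pi_{q,\ff_k}(\aa)=\frac{2X(\ff_k)}{q+1}\;\widehat\pi_{q,\ff_k}(X(\aa)\leq x_k)=o\Big(\frac{D(\ff_0)}p\Big),$$
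uniformly. Sum over $k$ and then let $u\to\infty$. Since $D(\aa)\leq2X(\aa)$ and $p=o(D(\ff_0))$, we get the last assertion of (ii).

Finally, exactly $D(\aa)+1$ edges cease to be free at a step of type $(\aa,I)$. The edges considered in (iii) thus form a proportion $o(1/\sqrt p)$ of all edges, and each draw is independent of the preceding ones given $M$. This proves (iii).
\end{proof}

\section{The isoperimetric profile}

With the notation \eqref{seq}, let $\psi$ be the continuous function on $[0,\infty)$ such that
\begin{equation}\label{psi}
\psi(\lambda)=S_k+V_k(\lambda-\Lambda_k)=P_k+\lambda V_k\qquad\text{for }\Lambda_k\leq\lambda\leq\Lambda_{k+1}.
\end{equation}
It is concave, because $(V_k)$ is decreasing. We will show that the function $\Psi$ of \eqref{Psi} has the same law as $\psi$, by identifying both of them with the scaling limit of $K$.

\subsection{The scaling limit of the exploration}

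We take $A=1$ and run the exploration on the quadrangulation $Q_n$ of (F2). Let $\tau^n_i$ be the index of the draw at which the $i$-th major step takes place, and put $t_n(\lambda)=\lfloor\lambda/2c_n\rfloor$.

\begin{proposition}\label{scaling}
In the sense of finite-dimensional distributions,
$$\Big((2c_n\tau_i^n)_{i\geq1},\ \big(2c_nK(t_n(\lambda))\big)_{\lambda>0}\Big)\longrightarrow\Big((\Lambda_i)_{i\geq1},\ (\psi(\lambda))_{\lambda>0}\Big).$$
Moreover, for every $\lambda>0$, with a probability tending to $1$, every rejected draw among the first $t_n(\lambda)$ falls on an edge that ceased to be free at a major step.
\end{proposition}

\begin{proof}
Let $k_1<k_2<\cdots$ be the indices of the major steps. We first stop the exploration as in Lemma \ref{minor}. By part (i) of that lemma, the points $k_i^2/p_n$ converge to the points $E_1+\cdots+E_i$ of a Poisson process with unit rate. Since $4c_n^2p_n\to6L$, this means that $2c_nk_i\to S_i$. By part (ii), minor steps change $\#\ff_k/n$ by $o(1)$ in total. At a major step we have $q^2/2\sim L^2n$, and Lemma \ref{forest}(ii) shows that the increment of $L^2n/\#\ff_k$ converges to the square of a Gaussian variable.

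These limits hold conditionally on the past, uniformly, and the limit laws do not depend on the past. By induction on $i$, the pairs $(2c_nk_i,\#\ff_{k_i}/n)$ converge jointly to $(S_i,V_i)$ until the exploration is stopped. All $V_i$ are positive and $S_i\to\infty$, so the stopping is removed by letting $\alpha\to0$ and then $T\to\infty$.

Between steps $k_i$ and $k_{i+1}$ (with $k_0=0$), the parameter of the geometric waiting times in Proposition \ref{transition} is $\#\ff_{k_i}/n+o(1)$. By the law of large numbers, the rescaled function $K$ converges to the function that starts from $0$ and has slope $V_i$ while its value is between $S_i$ and $S_{i+1}$. This function is $\psi$, and it reaches $S_i$ at time $\Lambda_i$. The last assertion follows from Lemma \ref{minor}(iii).
\end{proof}

\subsection{The Brownian disk}

\noindent\textit{Proof of Theorem \ref{profile}.} By scaling, we may assume that $A=1$. For $\lambda>0$, let $\nu_{n,\lambda}$ be the empirical measure of the midpoints of the first $t_n(\lambda)$ draws. By (F2), the number of balls of a given radius needed to cover $Q_n$ is tight. Since $t_n(\lambda)\to\infty$, the Prokhorov distance between $\nu_{n,\lambda}$ and $\mu_n$ tends to $0$ in probability.

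Passing to a subsequence and using Skorokhod's representation theorem, we may assume that the convergences in (F2) and in Proposition \ref{scaling} hold together almost surely, for all rational $\lambda$. After a further extraction, the following also holds almost surely for all rational $\lambda$: the measures $\nu_{n,\lambda}$ converge to the volume measure of $\D$, and the last property of Proposition \ref{scaling} is satisfied for all large $n$. Fix such a realization, an integer $k\geq0$ and a rational $\lambda\in(\Lambda_k,\Lambda_{k+1})$. We write $t=t_n(\lambda)$ and $\nu_n=\nu_{n,\lambda}$.

\smallskip
We first show that $\psi(\lambda)\leq\Psi(\lambda)$. Let $\Gamma$ be a finite family of rectifiable loops in $\D$. Subdivide the loops finely, approximate the subdivision points by vertices of $Q_n$, and join these by geodesics. We obtain families $\Gamma_n$ of closed walks that converge uniformly to $\Gamma$, with $\limsup\len(\Gamma_n)\leq\len(\Gamma)$. Let $R_n$ be the set of faces around which some walk of $\Gamma_n$ has a nonzero winding number. Every edge of $\partial R_n$ is used by $\Gamma_n$, and every edge whose midpoint is in $\In(\Gamma_n)$ is incident to $R_n$. By Lemma \ref{rank},
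$$2c_nK(t)\leq\len(\Gamma_n)+2c_nt\,\big(1-\nu_n(\In(\Gamma_n))\big).$$
Lemma \ref{winding} now gives $\psi(\lambda)\leq\len(\Gamma)+\lambda(1-|\In(\Gamma)|)$.

\smallskip
We turn to the reverse inequality. For large $n$, exactly $k$ major steps occur during the first $t$ draws. Consider the holes of $M^{(K(t))}$ that contain the patches of these steps, and let $\Gamma_n$ be the family of their contours. It has at most $k$ members. Every rejected draw lies on $\Gamma_n$ or in $\In(\Gamma_n)$. So do the accepted draws contained in these holes, whose number is $\len(\Gamma_n)/2c_n$. Writing $O_n$ for the set of points that are neither on $\Gamma_n$ nor in $\In(\Gamma_n)$, we get
$$\len(\Gamma_n)+2c_nt\;\nu_n(O_n)\leq2c_nK(t).$$
In particular, the lengths are bounded. By the Arzel\`a--Ascoli theorem, a subsequence of $(\Gamma_n)$ converges uniformly to a family $\Gamma$ of at most $k$ loops in $\D$. Length is lower semicontinuous, and Lemma \ref{winding} yields
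$$\len(\Gamma)+\lambda(1-|\In(\Gamma)|)\leq\psi(\lambda).$$

Hence $\Psi(\lambda)=\psi(\lambda)$, and $\Gamma$ is a minimizer in \eqref{Psi}. Both functions are concave and vanish at $0$, so that $\Psi=\psi$ everywhere. The affine function $\lambda'\mapsto\len(\Gamma)+\lambda'(1-|\In(\Gamma)|)$ lies above $\psi$ and touches it at $\lambda$. By \eqref{psi}, this forces $|\In(\Gamma)|=1-V_k$ and $\len(\Gamma)=P_k$.

Finally, $\ii$ is nondecreasing and vanishes at $0$, and $\Psi(\lambda)=\inf_v\{\ii(v)+\lambda(1-v)\}$. The greatest convex minorant of $\ii$ is thus $v\mapsto\sup_{\lambda\geq0}\{\psi(\lambda)-\lambda(1-v)\}$. By \eqref{psi}, this is the broken line of the theorem, and the family $\Gamma$ realizes its vertex of index $k$. \hfill$\square$

\medskip
\noindent\textit{Proof of Theorem \ref{cheeger}.} We keep the representation of Theorem \ref{profile}. Every loop satisfies $\len(\gamma)\geq\Lambda_1|\In(\gamma)|$, and the inequality is strict if $|\In(\gamma)|>A-V_1$. Equality holds for a loop that encloses the volume $A-V_1$. So $h(\D)=\Lambda_1=\sqrt{6LE_1}/A$, and the largest optimal volume is $A-V_1=A^2G_1^2/(L^2+AG_1^2)$. \hfill$\square$

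\medskip
\noindent\textit{Proof of Corollary \ref{sharp}.} By the law of large numbers, $S_k^2\sim6Lk$ and $V_k\sim L^2/k$. It follows that $\Lambda_k-\Lambda_{k-1}\sim(S_k^3-S_{k-1}^3)/18L^3$, and then that $\Lambda_kV_k\sim S_k/3$. Hence $P_k\sim2S_k/3$ and
\begin{equation}\label{lln}
P_k^2\,V_k\longrightarrow\frac83\,L^3.
\end{equation}
The result follows since $\ii$ is monotone, $\ii(A-V_k)=P_k$ and $V_{k+1}/V_k\to1$. \hfill$\square$

\subsection{The Brownian plane}

\noindent\textit{Proof of Theorem \ref{plane}.} For $\lambda>0$, set
$$\Psi_r(\lambda)=\inf_\Gamma\big\{\len(\Gamma)+\lambda\,|\Col(\Gamma)|\big\},$$
where $\Gamma$ ranges over finite families of loops in $U_r$. We will obtain $\Psi_r$ as a limit of the functions \eqref{Psi} of large disks.

By (F4), we can couple the spaces $\bm_v$ with $\pp$ in such a way that, with a probability tending to $1$ as $v\to\infty$, they share a ball centered at the root whose radius tends to infinity. Every bounded subset of $\pp$ is then, with high probability, a subset of $\bm_v$ as well. We use this identification without further comment.

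For $s<s'$, the annulus $B^\bullet_{s'}\setminus B^\bullet_s$ is connected. Indeed, each of its points is joined within the annulus to $\partial B^\bullet_{s'}$, and the latter set is connected, being the boundary of a complementary component of a planar continuum. For the same reason, $\bm_v\setminus B^\bullet_s$ is connected. In particular, $U^v=\bm_v\setminus B_r^\bullet$ is with high probability the component with the largest volume of the complement of the ball of radius $r$. Its boundary length is $Z_r$ and its volume is $|\bm_v|-|B_r^\bullet|$.

The law of $|\bm_v|/v$ does not depend on $v$, so that $|U^v|>v$ with high probability. Conditioning $\mathbb N_0$ on $\{|\bm|>v\}$ is thus the same, up to $o(1)$ in total variation, as conditioning the largest component to have volume greater than $v$. By (F3), and with the same error, the closure of $U^v$ is a Brownian disk given its boundary length and volume. Let $\Psi^v$ be its function \eqref{Psi}. For $\lambda>0$, the variable $\psi(\lambda)$ depends continuously on $1/A\in[0,\infty)$. Hence $(Z_r,\Psi^v)$ converges, in the sense of finite-dimensional distributions, to $(Z_r,\psi)$, where $\psi$ has parameters $L=Z_r$ and $A=\infty$. We claim that
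\begin{equation}\label{local}
\Psi^v(\lambda)\longrightarrow\Psi_r(\lambda)\quad\text{in probability, for every }\lambda>0.
\end{equation}

For loops in $U^v$, define the collar to be the complement of $\In(\Gamma)$ in $U^v$. Fix $s>r$. With high probability, $\pp$ and $\bm_v$ share a closed Jordan domain that contains $B^\bullet_s$. By the Schoenflies theorem, this identification extends to a homeomorphism between $\pp\cup\{\infty\}$ and $\bm_v$. Consequently, if a family of rectifiable loops and its collar are contained in $B^\bullet_s$ in one of the two spaces, the family has the same collar in the other space, up to a null set. Its length is also the same, because the intrinsic metric of $U^v$ gives the same lengths as the ambient metric. In $\pp$, a collar with finite volume is bounded. Applying this remark to an almost optimal family in $\pp$, we get $\Psi^v(\lambda)\leq\Psi_r(\lambda)+o(1)$ in probability.

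For the reverse bound, fix $\ve>0$. By Theorem \ref{profile}, $\Psi^v(\lambda)$ is attained by a family whose cardinality, length and collar volume are tight as $v\to\infty$. Since the metric of the disk extends the intrinsic metric of $U^v$, we can approximate these loops uniformly by loops in $U^v$ with almost the same lengths. Winding numbers are continuous, so the volume of the collar changes arbitrarily little. Thus there is an integer $m$ such that, for large $v$, with probability at least $1-\ve$, some $\ve$-optimal family $\Gamma$ in $U^v$ has cardinality, length and collar volume at most $m$.

In $\pp$, choose $m+1$ annuli $B^\bullet_{s'}\setminus B^\bullet_s$ with $s>r$, with volumes greater than $m$ and at mutual distances greater than $m$. One of them meets no loop of $\Gamma$. It is connected and too large to lie in the collar, so it is contained in $\In(\gamma)$ for some $\gamma\in\Gamma$. A loop outside $B^\bullet_{s'}$ has a constant winding number on the connected set $B^\bullet_{s'}$, which contains the root. So $\gamma$ lies in $B^\bullet_s$, and $\In(\gamma)$ contains the connected set $\bm_v\setminus B^\bullet_s$. We may therefore discard the loops outside $B^\bullet_{s'}$ without changing the collar. The remaining family and its collar lie in $B^\bullet_s$, and this gives $\Psi_r(\lambda)\leq\Psi^v(\lambda)+\ve$. The claim \eqref{local} is proved.

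We may now assume that $\Psi_r=\psi$, with $L=Z_r$ and $A=\infty$. Note that $\Lambda_1=0$ and $P_1=S_1$ in this case. The first assertion of the theorem follows by Legendre duality, as for the disk.

A family has a collar of finite volume if and only if one of its loops winds around the root. Hence $\mathcal L_r=\psi(0+)=\sqrt{6Z_rE_1}$, which is the conditional law announced. Writing $Z_r=\frac23r^2Y$, where $Y$ is a standard Gamma variable with parameter $3/2$, we obtain
$$\P(\mathcal L_r>x)=\frac2{\sqrt\pi}\int_0^\infty\sqrt y\;e^{-y-x^2/(4r^2y)}\,dy=\Big(1+\frac xr\Big)e^{-x/r}.$$

Finally, let $k\geq1$ and $\lambda\in(\Lambda_k,\Lambda_{k+1})$. Since $\psi$ is affine near $\lambda$, the collar volumes and the lengths of a minimizing sequence for $\Psi_r(\lambda)$ converge to $V_k$ and $P_k$. Therefore $\jj_r(v)\leq P_k\leq\jj_r(V_k)$ for every $v>V_k$. The last assertion follows from \eqref{lln}, which remains true when $A=\infty$. \hfill$\square$

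\section{Asymptotics for maps with prescribed degrees}

In this section we prove Theorem \ref{universal}. The argument uses only the first major step, and requires no scaling limit for the maps.

\medskip
\noindent\textit{Proof of Theorem \ref{universal}.} Rooted maps have no symmetries, so we may label the inner faces of $M_n$ and run the exploration. Write $p=p_n$, $D_0=D(\ff_0)$, and
$$H=\tfrac12\vol(M_n)\,h(M_n)=\min_R\ \frac{\#\partial R}2\cdot\frac{D_0}{D(R)}.$$
Let $\kappa$ be the index of the first major step. By Lemma \ref{minor}(i) and (ii), $\P(\kappa>x\sqrt p)\to e^{-x^2}$. It is thus enough to prove that $H/\kappa\to1$. All limits below hold in probability.

By Lemma \ref{minor}(ii), just before step $\kappa$ we have $\#\ff_{\kappa-1}\sim n$ and $D(\ff_{\kappa-1})\sim D_0$, and the largest degree of a hole is tight. Let $(\aa,I)$ be the type of step $\kappa$, and let $y=(\kappa-1)X(\aa)/W$ be the mean of $\ell(I)$ under $\chi_\aa$. Lemma \ref{forest}(i) shows that
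$$y\longrightarrow\infty,\qquad y\sim\kappa\,\frac{D(\aa)}{D_0}.$$
The variance of $\ell(I)/y$ under $\chi_\aa$ is at most $\max_i\ell_i/y$, which tends to $0$. Hence $\ell(I)\sim y$, and this remains true after biasing by $\ell(I)$. The set $R$ of faces of $M_n$ that lie in the new hole contains $\aa$ and satisfies $\#\partial R\leq2\ell(I)+2$. We conclude that
\begin{equation}\label{upper}
H\leq(1+o(1))\,\kappa.
\end{equation}

Conversely, choose a set $R_*$ that realizes $H$, as a function of $M_n$, and put $b=\frac12\#\partial R_*\geq1$. Let $\tau$ be the index of the $(b+1)$-th draw incident to $R_*$. By Lemma \ref{minor}(iii), with high probability the first $\kappa$ draws are all accepted. Lemma \ref{rank} then implies that
\begin{equation}\label{lower}
\P(\tau>\kappa)\longrightarrow1.
\end{equation}
At least $D(R_*)$ edges are incident to $R_*$. Given $M_n$, the variable $\tau$ is thus a sum of $b+1$ independent geometric variables, whose common parameter is at least
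$$\frac{D(R_*)}{D_0+p}=\frac bH\cdot\frac{D_0}{D_0+p},$$
and the last factor tends to $1$. In particular $\E[\tau\mid M_n]\leq3H$ for large $n$, and \eqref{lower} shows that $H\to\infty$.

Fix $b_0\geq1$. When $b\leq b_0$ and $H$ is large, $\P(\tau\leq H/2\mid M_n)$ is bounded below by a positive constant that depends only on $b_0$. On the other hand, $\P(\tau\leq H/2)\to0$ by \eqref{upper} and \eqref{lower}. It follows that $b\to\infty$. Chebyshev's inequality now gives $\tau\leq(1+o(1))H$, and so $\kappa\leq(1+o(1))H$ by \eqref{lower}. Together with \eqref{upper}, this completes the proof. \hfill$\square$

\medskip
We end with a comment on the scope of the method. It relies on the submodular inequality \eqref{submod}, and so applies when the volume enters the problem linearly. This is why it gives the convex minorant of the profile, and the values of the profile at the vertices of that minorant, but not the values in between. For the same reason it does not give the law of the Cheeger constant of the Brownian sphere, whose definition restricts the enclosed volume to at most one half of the total. We leave these two questions open.

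\end{document}
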